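\documentclass[reqno,10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{subsct}[theorem]{}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\DD}{\mathbb D}
\newcommand{\cC}{\mathcal C}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}

\title[Gonality of limits of plane curves]
{Gonality of limits of plane curves via Euler characteristics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every smooth limit of smooth plane curves of degree $d$ has
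gonality at least an absolute constant times $d$. More generally, if the limit
has a map of degree $k$ onto a curve of genus $h$, then $d$ is at most an
absolute constant times $k\sqrt{h+1}$. Both bounds have the best possible order.
\end{abstract}

\maketitle

\section{Introduction}

\begin{subsct}
{\bf The problem.} Suppose that a family of smooth complex plane curves of
degree $d$ specializes, as a family of abstract curves, to a smooth curve $C$.
We call $C$ a \emph{smooth limit of degree $d$}. It need not be a plane curve.
For instance, for general forms $E$ and $G$ the curves
$$
E^k+tG=0
$$
specialize to a $k$-sheeted cover of the curve $E=0$. How special can $C$ be?

The question belongs to the study of degenerations to curves with multiple
components. Zeuthen \cite{Z} recorded such a degeneration by the limit of the
dual curves, which in the example above remembers the branch points of the
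cover. That limit was computed for wider classes of families by van Gastel
\cite{vG}, by Katz \cite{Ka}, and by Esteves, Medeiros and Sousa \cite{EMS}.
Those works start from a family and find its limit. Here we ask for a
restriction that the limit obeys whatever the family.

The first invariant to consider is the gonality. A smooth plane curve of degree
$d$ has gonality $d-1$, but the gonality can drop in the limit. Hyperelliptic
curves of genus $3$ are limits of quartics, and Griffin \cite{G} showed that
hyperelliptic curves of genus $6$ are limits of quintics.

DeVleming and Stapleton \cite{DS}, motivated by Mori's question on limits of
hypersurfaces \cite{M}, found many more examples. For each solution
$a\le b\le c$ of $a^2+b^2+c^2=3abc$ with $c>2$, and each multiple $d$ of $c$,
they construct smooth limits of degree $d$ and gonality at most $abd/c$. This
number is close to $d/3$ when $a$ is large. They conjectured that smooth limits
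of prime degree lie on log terminal degenerations of the plane, noted that this
would bound their gonality, and proved it for $d=5$ and $d=7$. Degenerations of
the plane with worse singularities are much less understood; see \cite{CU} for
the case of rational singularities. We know of no earlier lower bound for the
gonality in general degree, not even one that excludes hyperelliptic limits for
large $d$.

We prove that there is an absolute constant $c>0$ such that
$$
\operatorname{gon}(C)\ge c\,d
$$
for every smooth limit $C$ of degree $d$; this is Corollary~\ref{cor}. Thus, for
each $k$, the closure in $M_g$ of the locus of plane curves misses the $k$-gonal
locus in all but finitely many degrees. The corollary is the case $h=0$ of
Theorem~\ref{main}, which says that a map of degree $k$ from $C$ onto a curve of
genus $h$ forces $d\le c_0k\sqrt{h+1}$. No assumption is made on the degree, the
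family, or the singularities of a degenerate plane containing $C$.
\end{subsct}

\begin{subsct}
{\bf The method.} For each $n<d$, the system cut out by curves of degree $n$ has
a limit on $C$, and the limit maps $C$ onto a curve $E_n$. Put
$e:=d/\deg(C\to E_n)$. Our main step, Theorem~\ref{genus}, says that for $n$
larger than an absolute constant the genus of $E_n$ is at least a constant times
$e^2$. It also says that the lower bound approaches $e^2/2$, the genus of a plane
curve of degree $e$, as one climbs the tower of the $E_n$. A Castelnuovo
inequality at each step of the tower then bounds the gonality. The precise
coefficient $1/2$ matters, because the number of steps is unbounded.

To bound the genus we use a minimal model of the degenerating pair formed by the
plane and the curve. Such models were used to study plane curves by Hassett
\cite{Ha} and Hacking \cite{H}, and in \cite{DS}. Following the roots of the
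equation on a generic line, we find a chain of ruled components in the special
fiber, whose bases include the $E_n$. We show that the chain takes up almost all
of the Euler characteristic of the complement of the plane curve. By the
logarithmic Bogomolov--Miyaoka--Yau inequality, the other components then carry
few logarithmic $2$-forms. So most of the multivalued forms
$G\,dx\wedge dy/F^{e/d}$ leave a nonzero residue on $E_n$, and there are about
$e^2/2$ of them.

Several ideas are borrowed. Matsuoka and Sakai \cite{MS} used the same inequality
to bound the degree of a rational cuspidal curve by its multiplicities. The
orders of forms along components are the weights of Musta\c t\u a and Nicaise
\cite{MN}. Lemma~\ref{conn} adapts the connectedness principle of Koll\'ar and
Shokurov, and our counts along fibrations follow Suzuki \cite{S}.

We do not compute the constant $c$. By the examples above it is at most $1/3$. Is
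the gonality of a smooth limit always greater than $d/3$? Does a linear bound
hold for stable limits as well? We leave both questions open.
\end{subsct}

\begin{subsct}
{\bf Outline.} In Section~\ref{systems} we describe the curves $E_n$ in terms of
discs on a generic line. In Section~\ref{models} we find the chain of ruled
components, and in Section~\ref{euler} we estimate Euler characteristics. In
Section~\ref{forms} we count forms and bound the genus of $E_n$. The gonality is
bounded in Section~\ref{gonality}.
\end{subsct}

\section{Limits of linear systems}\label{systems}

\begin{subsct}\label{setup}
{\bf Smooth limits.} Let $d\ge4$ and $g:=\binom{d-1}2$. A smooth limit of degree
$d$ is a smooth projective complex curve in the closure in $M_g$ of the locus of
smooth plane curves of degree $d$. Fix one, $C$. There are a smooth curve $T$, a
point $0\in T$, and a smooth projective family $\cC\to T$ with fiber $C$ over $0$
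whose generic fiber $C_K$ is a curve of degree $d$ in $\PP^2_K$. Here $K$ is the
function field of $T$. Let $R$ be the local ring at $0$ and $t$ a uniformizer. We
may shrink $T$ and make finite base changes. A constant is \emph{absolute} if it
depends neither on $d$ nor on the family.

A reduced component of the special fiber of a normal model of a $K$-variety
defines a valuation $v$ with $v(t)=1$. The \emph{reduction} $\bar G$ of a nonzero
function $G$ is the restriction of $t^{-v(G)}G$ to the component. The reductions
of the nonzero members of a finite-dimensional $K$-space form, with $0$, a
$\CC$-space of the same dimension.

Choose affine coordinates $x,y$ on $\PP^2_K$ that are units at the generic point
of $C$ in $\cC$, with $\bar x$ nonconstant on $C$. Let $F\in K[x,y]$ define $C_K$,
and let $S_n\subset K[x,y]$ be the space of polynomials of degree at most $n$. For
$1\le n<d$, let $V_n\subset\CC(C)$ be the reduction of $S_n$. It has dimension
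$\binom{n+2}2$. The poles of its members are bounded by $nH$, where $H$ is the
limit of the divisor at infinity and has degree $d$.

Let $E_n$ be the smooth projective curve whose function field is generated by
$V_n$. For any curve $B$ dominated by $C$, put
$$
e(B):=d/\deg(C\to B).
$$
If $\delta_n$ is the degree of the moving part of $V_n$ on $E_n$, then
\begin{equation}\label{delta}
n(n+3)/2\le\delta_n\le n\,e(E_n).
\end{equation}
In particular $e(E_n)\ge(n+3)/2$, and so $E_{d-1}=C$.
\end{subsct}

\begin{subsct}\label{discs}
{\bf Discs.} Let $\cO$ be the strict henselization of $R[x]_{(t)}$. It is a
discrete valuation ring with uniformizer $t$, and its residue field $\Omega$ is an
algebraic closure of $\CC(x)$. The Galois group $\Gamma$ of $\Omega/\CC(x)$ acts on
$\cO$. Extend the valuation $v$ of $\cO$ to an algebraic closure of its fraction
field. The \emph{roots} of a member of $K[x,y]$ are its roots there as a polynomial
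in $y$.

At the generic point of $C$, the surface $\cC$ is \'etale over $R[x]$. So its local
ring embeds in $\cO$. Let $y_0$ be the image of $y$. It is a root of $F$, and its
stabilizer in $\Gamma$ has fixed field $\CC(C)\subset\Omega$.

For $s\in\mathbb Z$, consider the disc $\DD(s):=\{z: v(z-y_0)\ge s\}$, with
coordinate $u:=(y-y_0)/t^s$. The Gauss valuation in $u$ restricts to a divisorial
valuation of $K(x,y)$. The reduction of a polynomial $G$ lies in $\Omega[u]$, and
its roots are the reductions of the roots of $G$ in $\DD(s)$. The stabilizer of
$\DD(s)$ in $\Gamma$ has as fixed field the function field of a curve $B(s)$. The
degree of $C\to B(s)$ is the number of conjugates of $y_0$ in $\DD(s)$. The
stabilizer acts on $u$ by translations, and the residue field of the valuation is
the fixed field in $\Omega(u)$. This is the function field of a surface $Z(s)$
ruled over $B(s)$. On it, $u=\infty$ defines a section and $u=0$ defines a curve
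birational to $B(s+1)$.

Let $M_n$ be the moving part of the reduction of $S_n$, on a smooth model of $Z(s)$
where it is free. Then
\begin{equation}\label{bezout}
M_n\cdot M_{n'}\le nn'.
\end{equation}
Indeed, general members meet transversally, at points where a model of $\PP^2_K$ is
smooth over $R$. These points lift to isolated common points of two plane curves of
degrees $n$ and $n'$.
\end{subsct}

\begin{lemma}\label{tower}
Let $1\le n<d$. If a nonzero member of $S_n$ has a root in $\DD(s)$, then
$E_n=B(s')$ for some $s'>s$.
\end{lemma}

\begin{proof}
Let $G\in S_n$ have coefficients in $R$, not all divisible by $t$. Then $v(G(y_0))$
is bounded above independently of $G$, because $S_n$ injects into $K(C_K)$. If $z$
is a root of $G$ with $v(z-y_0)\ge0$, then $v(z-y_0)\le v(G(y_0))$. The numbers
$v(z-y_0)$ have denominator at most $n$. So they attain a maximum $\sigma\ge s$ as
$G$ and $z$ vary. We show that $E_n=B(\lfloor\sigma\rfloor+1)$. A base change alters
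neither $V_n$ nor the stabilizer of a disc, so we may assume that $\sigma$ is an
integer.

Let $A$ be the reduction of $S_n$ on $Z(\sigma)$, and $B$ the curve $u=0$. By the
choice of $\sigma$, no nonzero member of $A$ vanishes on $B$, and some member
involves $u$. Thus $A$ restricts isomorphically to $V_n$ on $B$. Since $A$ contains
$1$ and $x$, it maps $Z(\sigma)$ onto a surface $Z'\subset\PP^N$, where
$N=n(n+3)/2$. The image $B'$ of $B$ is nondegenerate, so $\deg B'\ge N$.

Now $\deg Z'\ge N-1>n^2/2$, so the map to $Z'$ is birational by \eqref{bezout}.
Suppose that $B\to B'$ is not birational. By Zariski's main theorem, $Z'$ is
singular along $B'$. A general hyperplane section of $Z'$ is then an integral
nondegenerate curve in $\PP^{N-1}$, of degree at most $n^2<2(N-1)$, with at least
$N$ singular points. But by Castelnuovo's bound its arithmetic genus is at most
$n^2-(N-1)<N$. This is a contradiction.
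\end{proof}

\section{Minimal models}\label{models}

\begin{subsct}\label{model}
{\bf The model.} We use semistable reduction, the minimal model program and log
abundance for threefolds \cite{KM}, \cite{KMM}. After a base change, they give a
$\mathbb Q$-factorial projective model $\cY\to T$ of $\PP^2_K$ with reduced special
fiber $Y=\sum Y_i$ and the following property. If $\cC$ now denotes the closure of
$C_K$, then $(\cY,Y+\cC)$ is dlt and $K_\cY+\cC$ is semiample over $T$. By
adjunction, $\cC\to T$ is a family of nodal curves with nef dualizing sheaf. Its
stable model is smooth, so it is our original family. The curve $C$ lies in a single
component $Y_1$, and no other component meets $\cC$. Let $L\subset\cY$ be the
closure of the line at infinity.

Each $Y_i$ is normal, and $\cY$ is smooth at the generic point of each curve in $Y$.
Put
$$
\Delta_i:=(Y-Y_i+\cC)|_{Y_i},\qquad P_i:=K_{Y_i}+\Delta_i=(K_\cY+\cC)|_{Y_i},
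\qquad U_i:=Y_i-\Delta_i.
$$
Then $\Delta_i$ is reduced, $(Y_i,\Delta_i)$ is dlt, and $P_i$ is semiample. So $Y_i$
has quotient singularities, and $\Delta_i$ is a nodal curve with smooth components.
We call $Y_i$ \emph{big} if $P_i^2>0$.

At a point on three components of $Y+\cC$, the pair has simple normal crossings. At
a point on exactly two, take the local cyclic cover, \'etale off the point, that
makes both Cartier. Upstairs the pair is dlt, so the two components cut out a smooth
curve. Hence the pair upstairs has simple normal crossings.

Call a point of a component $B$ of $\Delta_i$ \emph{special} if it is a node of
$\Delta_i$ or a singular point of $Y_i$. At the other points of $B$, the threefold
$\cY$ is smooth. By adjunction,
\begin{equation}\label{adj}
P_i|_B=K_B+\operatorname{Diff},
\end{equation}
where $\operatorname{Diff}$ has coefficient $1$ at the nodes, a coefficient in
$[1/2,1)$ at the other special points, and $0$ elsewhere.

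We need two deep facts about surfaces. The first is the logarithmic
Bogomolov--Miyaoka--Yau inequality (\cite{L}, Thm.~0.1). It states that a projective
log canonical surface pair $(S,\Delta)$ with $K_S+\Delta$ effective up to a multiple
satisfies $(K_S+\Delta)^2\le3e_{\rm orb}(S,\Delta)$. For our pairs, $e_{\rm orb}$ is
the topological Euler characteristic $\chi(U_i)$ minus nonnegative terms coming from
the singular points of $U_i$. Thus
\begin{equation}\label{bmy}
0\le P_i^2\le3\chi(U_i).
\end{equation}
The second is effective birationality (\cite{A}; \cite{HMX}, Thm.~1.3). It states
that there is an absolute integer $b$ such that $|b(K_S+\Delta)|$ defines a
birational map whenever $(S,\Delta)$ is a projective log canonical surface pair with
$\Delta$ reduced and $K_S+\Delta$ big. So if $Y_i$ is big and $f$ is a curve through
a general point of it, then
\begin{equation}\label{eff}
P_i\cdot f\ge1/b.
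\end{equation}
\end{subsct}

\begin{proposition}\label{chain}
There are an integer $r\ge0$ and distinct components $Y_1,\dots,Y_{r+1}$, whose
valuations are those of consecutive discs $\DD_1\subset\dots\subset\DD_{r+1}$ about
$y_0$, with the following properties. Let $B_j$ be the curve attached to $\DD_j$, and
$m_j$ the number of roots of $F$ in $\DD_j$. Put $B_0:=C$ and $m_0:=1$.
\begin{enumerate}
\item The curves $B_0,\dots,B_r$ are irrational, and $B_{r+1}$ is rational.
\item For $1\le j\le r+1$, the curve $u=0$ on $Y_j$ is a component of $\Delta_j$
isomorphic to $B_{j-1}$, and $\bar F$ vanishes to order $m_{j-1}$ along it.
\item For $1\le j\le r$, the ruling $\pi_j\colon Y_j\to B_j$ is a morphism. The
horizontal components of $\Delta_j$ are $B_{j-1}$ and the section $u=\infty$. This
section is the curve $B_j$ of $Y_{j+1}$.
\item For $j\le r$, we have $m_j=\deg(C\to B_j)$.
\end{enumerate}
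The curves attached to the discs about $y_0$ smaller than $\DD_{r+1}$ are among
$B_0,\dots,B_r$.
\end{proposition}

\begin{proof}
Resolve the singularities of $\cY$ and the rational map given by $x$, changing
nothing where $\cY$ is smooth and $x$ is a morphism. Base change the resulting map to
$\PP^1\times T$ to $\operatorname{Spec}\cO$. We get a regular model $\Lambda$ of the
$y$-line over $\cO$. Its special fiber is a tree of smooth rational curves, which we
root at the section $y=\infty$. The group $\Gamma$ acts on the rooted tree. A reduced
component corresponds to a disc, and adjacent reduced components correspond to
consecutive discs. We say that a component is \emph{above} those on its path to the
root.

The closure in $\cY$ of a line contains no irrational curve of $Y$. So $x$ is a unit
at the generic point of $C$ in $\cY$. Thus the section $y_0$ meets a reduced
component $f_1$ that comes from $Y_1$.

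Let $f$ be a component of the tree that comes from a component $Y_i$. Then $Y_i$ is
birationally ruled over the curve $B$ attached to the stabilizer of $f$. Suppose that
$B$ is irrational. The ruling is then a morphism, since $Y_i$ has rational
singularities, and $f$ is its geometric generic fiber. The horizontal curves of $Y_i$
are irrational, and $x|_{Y_i}$ comes from $B$. So $x$ is a unit on $\cY$ at their
generic points, and the resolution changes nothing there. It follows that the
neighbors of $f$ come from components of $Y$. It also follows that the points of $f$
on a neighbor or on $\cC$ are exactly the points of $\Delta_i$. The section
$y=\infty$ lies in $L$, so it misses $f$.

A neighbor above $f$ has a smaller stabilizer, hence an irrational base. By
induction, the previous paragraph applies to all components above $f$. If such a
component, or $f$ itself, has nothing above it, then it meets $\cC$, because $P_i$ is
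nef for all $i$. The sections of $\cC$ that meet these components pass through the
generic point of $C$, so they are conjugates of $y_0$. Thus the part of the tree above
$f$ is a union of paths leading to conjugates of $y_0$, and $F$ has no other roots in
the disc of $f$.

Let $f_1,f_2,\dots$ be the path from $y_0$ to the root. Let $f_{r+1}$ be its first
component that has a rational base. We have shown that it exists, and that
$f_1,\dots,f_{r+1}$ come from components $Y_1,\dots,Y_{r+1}$. These are distinct,
since the $f_j$ lie at different distances from the root. For $j\le r$, an element of
$\Gamma$ that sends $y_0$ into $\DD_j$ fixes $f_j$. So the stabilizer of $f_j$
permutes transitively the points of $\Delta_j$ on $f_j$ other than $u=\infty$. All the
statements follow.
\end{proof}

We write $g_j:=g(B_j)$ and $e_j:=d/m_j$. Thus $e_j=e(B_j)$ for $j\le r$, and the $e_j$
do not increase with $j$.

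\section{Euler characteristics}\label{euler}

\begin{subsct}\label{theta}
{\bf A form without zeros.} Consider the multivalued form
$\theta:=dx\wedge dy/F^{3/d}$. As a section of the relative canonical sheaf, it has
divisor $-(3/d)\cC-\sum a_iY_i$ for some $a_i\in\mathbb Q$. Its reduction
$\bar\theta$ on $Y_i$ has divisor $-\Theta_i$, where
$$
\Theta_i:=\frac3d\,\cC|_{Y_i}+\sum_{i'\ne i}(1+a_{i'}-a_i)Y_{i'}|_{Y_i}.
$$
Hence
\begin{equation}\label{slopes}
P_i\equiv\Delta_i-\Theta_i=\Big(1-\frac3d\Big)\cC|_{Y_i}
+\sum_{i'\ne i}(a_i-a_{i'})Y_{i'}|_{Y_i}.
\end{equation}
For $j\le r+1$ we have $\bar\theta=dx\wedge du/\bar F^{3/d}$ on $Y_j$, where $\bar F$
has degree $m_j$ in $u$. So $\bar\theta$ has a pole of order $2-3/e_j$ along
$u=\infty$, and a pole of order in $[0,3/e_j]$ along each other horizontal curve. In
particular,
\begin{equation}\label{incr}
a_{j+1}-a_j=1-3/e_j\qquad(1\le j\le r).
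\end{equation}
\end{subsct}

\begin{lemma}\label{conn}
Let $1\le j\le r+1$, and assume $e_j>3$. Every negative definite connected component
of $\Delta_j$ contains the center of the divisor $u=\infty$. Furthermore, $\Delta_j$
has at most two connected components.
\end{lemma}

\begin{proof}
Let $S$ be a log resolution of $(Y_j,\Delta_j)$ on which the ruling is a morphism
$\pi$. Let $\Sigma\subset S$ be the section $u=\infty$, and put
$$
\Theta':=-\dv(\bar\theta)-(1-3/e_j)\Sigma,\qquad\lfloor\Theta'\rfloor=N-A,
$$
with $N$ and $A$ effective and without common components. Then $A$ is vertical, and
$\Sigma$ is the only horizontal component of $N$. We have
$A-N\equiv K_S+\{\Theta'\}+(1-3/e_j)\Sigma$, and $\Sigma$ is $\pi$-nef and $\pi$-big.
By Kawamata--Viehweg vanishing, $\pi_*\cO_S(A)\to\pi_*\cO_N(A)$ is surjective. The
source is invertible, so each stalk of the target is cyclic, hence indecomposable. A
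connected component of $N$ missing $\Sigma$ would decompose one of these stalks. So
$N$ is connected. As $U_j$ is klt and $\Theta_j$ is supported on $\Delta_j$, the image
of $N$ lies in $\Delta_j$.

Let $Z$ be a negative definite connected component of $\Delta_j$. Since $P_j$ is nef,
\eqref{slopes} implies that $\Theta_j$ has coefficients at least $1$ on $Z$. So $Z$
lies in the image of $N$, and the first statement follows.

The reductions of the functions $G/F^n$ with $G\in S_{nd}$ are regular on $U_j$ and
generate its function field. So $\Delta_j$ supports a big divisor. By the Hodge index
theorem, all but one of its connected components are negative definite.
\end{proof}

\begin{subsct}\label{defects}
{\bf Defects.} Let $1\le j\le r$ with $e_j>3$. For $q\in B_j$, let
$Z_q:=\pi_j^{-1}(q)$, a simply connected curve. Let $p_q$ be the number of points of
$B_{j-1}$ on $Z_q$, and define the \emph{defect}
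$$
\epsilon_q:=\chi(Z_q\cap U_j)-(1-p_q).
$$
It is zero for almost all $q$. Integrating over $B_j$ gives
\begin{equation}\label{ruled}
\chi(U_j)=2g_{j-1}-2g_j+\sum_{q\in B_j}\epsilon_q.
\end{equation}

Let $c_q$ be the number of connected components of $Z_q\cap\Delta_j$, and $c'_q$ the
number of those that meet $B_{j-1}$. We claim that
\begin{equation}\label{defect}
\epsilon_q\ge p_q-c'_q\ge0.
\end{equation}
Indeed, if $n_q$ components of $Z_q$ are not in $\Delta_j$, then
$\chi(Z_q\cap U_j)=1+n_q-c_q$. So $\epsilon_q=n_q+p_q-c_q$. If $n_q=0$, then
$c_q=c'_q=1$. Otherwise it suffices to show that $c_q\le c'_q+1$. This holds because,
by Lemma~\ref{conn}, each connected component of $Z_q\cap\Delta_j$ meets $B_{j-1}$ or
the section $B_j$.
\end{subsct}

\begin{proposition}\label{count}
The following statements hold.
\begin{enumerate}
\item If $0\le l\le r$ and $e_l>3$, then
$$
\sum_{i\notin\{1,\dots,l\}}\chi(U_i)+\sum_{j=1}^l\sum_{q\in B_j}\epsilon_q\le2g_l+1.
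$$
\item If $e_{r+1}>3$, then $\sum_{i\notin\{1,\dots,r+1\}}\chi(U_i)\le4$.
\end{enumerate}
\end{proposition}

\begin{proof}
The general fiber of $\cY-\cC$ has Euler characteristic $2g+1$. This number is the
integral over $Y$ of the Euler characteristics of the local Milnor fibers, with $\cC$
removed. By Subsection~\ref{model}, the integrand vanishes along each $\Delta_i$. On
$U_i$ it is $1$ at the smooth points. It is at least $1$ at the singular points,
because a Milnor fiber of a normal surface singularity is a Stein surface with $b_1=0$
\cite{GS}. So $\sum\chi(U_i)\le2g+1$, and Statement 1 follows from \eqref{ruled}.

For Statement 2 it is enough, by Statement 1, to show that $\chi(U)\ge2g_r-3$, where
$U:=U_{r+1}$. The surface $Y_{r+1}$ is rational. Let $\Delta'$ be the union of the
components of $\Delta_{r+1}$ other than $B_r$, and let $n$ be their number. If they are
numerically independent, then $\chi(Y_{r+1})\ge2+n$. By Lemma~\ref{conn},
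$\chi(\Delta_{r+1})\le2-2g_r+(n+1)$, and we are done.

Otherwise $U':=Y_{r+1}-\Delta'$ has a nonconstant unit. Resolve its base points, which
lie on $\Delta'$, and take the Stein factorization. We get a normal surface
$S\supset U'$ and a map $S\to\PP^1$ with connected general fiber $f$. Put
$\chi':=\chi(f\cap U')$. Let $\beta\ge2$ be the number of fibers contained in $S-U'$.
Let $\beta'$ be the number of connected components of $S-U'$ contained in the other
fibers.

Let $Z$ be one of those other fibers. Then $b_1(Z)\le2g(f)$, and some component of $Z$
meets $U'$. Each connected component of $Z-U'$ either meets the horizontal part of
$S-U'$ or is counted by $\beta'$. Therefore $\chi(Z\cap U')$ is at least $\chi'$ minus
the number of components of the second kind. Hence
$$
\chi(U')\ge(2-\beta)\chi'-\beta',\qquad\chi(U)=\chi(U')+2g_r-2+s,
$$
where $s$ is the number of points of $B_r\cap\Delta'$.

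By Lemma~\ref{conn}, all but at most one of the connected components of $\Delta'$ meet
$B_r$. So $s\ge\beta'-1$, which settles the case $\chi'\le0$. If $\chi'=1$, then $f$ is
rational. So $B_r$ is horizontal and meets each of the $\beta$ fibers. Thus
$s\ge\beta+\beta'-1$, which settles this case too.

Finally, suppose $\chi'=2$. Then $f$ is a smooth rational curve in $U'$ with $f^2=0$,
and it lies in the smooth locus of $\cY$. The coefficient of $B_r$ in $\Theta_{r+1}$ is
$3m_r/d$. So adjunction gives $m_r(B_r\cdot f)=2d/3$. The left side is the number of
zeros of $\bar F|_f$. But the poles of $\bar F|_f$ come from $L$, so their number is
divisible by $d$. This case is therefore impossible.
\end{proof}

\section{Counting forms}\label{forms}

\begin{subsct}\label{weights}
{\bf Weights.} Fix a rational number $\alpha\in(0,1]$ and an integer $n$ with
$0\le n\le\alpha d-3$. For $G\in S_n$, put
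$$
\eta_G:=G\,dx\wedge dy/F^\alpha.
$$
For $N$ sufficiently divisible, $\eta_G^N$ is a section of $N(K_\cY+\cC)$ on the generic
fiber. Let $N\wt_i(G)$ be its order along $Y_i$, and put $\wt(G):=\min_i\wt_i(G)$. This
is a norm on $S_n$. Its graded space
$$
W:=\bigoplus_{0\le\tau<1}\{\wt\ge\tau\}/\{\wt>\tau\}
$$
has dimension $\binom{n+2}2$ over $\CC$.

A class in $W$ represented by $G$ with $\wt(G)=\tau$ gives a section
$t^{-N\tau}\eta_G^N$ that is regular along $Y$. We define the \emph{restriction} of the
class to $Y_i$ to be the multivalued form $\bar\eta_G$ if $\wt_i(G)=\tau$, and $0$
otherwise. Its $N$-th power is a section of $NP_i$. As $(Y_i,\Delta_i)$ is log
canonical, the restriction has a pole of order at most $1$ along every divisor over
$Y_i$. Restriction is linear. It is nonzero on at most one graded piece of $W$, since
the $\wt_i(G)$ are all congruent modulo $\mathbb Z$. For $j\le r+1$, a nonzero
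restriction to $Y_j$ has the form
\begin{equation}\label{shape}
\bar G(u)\,dx\wedge du/\bar F(u)^\alpha.
\end{equation}
Put $\kappa:=3b+2$, with $b$ as in \eqref{eff}.
\end{subsct}

\begin{lemma}\label{few}
An element of $W$ that restricts to zero on every big component is zero. The
restriction of $W$ to a big component $Y_i$ has dimension at most $\kappa\chi(U_i)$.
\end{lemma}

\begin{proof}
The sections of $N(K_\cY+\cC)$ are pulled back from the relative ample model. The
special fiber of that model is the union of the images of the big components. This
proves the first statement.

Let the restriction to $Y_i$ have dimension $a\ge2$. It defines a linear system whose
moving part $M$, on a resolution, is such that $P_i-M$ is numerically equivalent to an
effective $\mathbb Q$-divisor. If the image is a surface, then $a-2\le M^2\le P_i^2$. If
it is a curve, then $M$ is a sum of at least $a-1$ fibers, and \eqref{eff} gives
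$P_i^2\ge P_i\cdot M\ge(a-1)/b$. In all cases $a\le bP_i^2+2$. Now use \eqref{bmy},
which also gives $\chi(U_i)\ge1$.
\end{proof}

\begin{lemma}\label{crude}
Let $1\le j\le r+1$, and let $\nu$ be an integer with $3\le\nu<e_j$. Then
$$
\binom{\nu-1}2\le\kappa\sum_{i\notin\{1,\dots,j\}}\chi(U_i).
$$
\end{lemma}

\begin{proof}
Take $\alpha:=\nu/d$ and $n:=\nu-3$. On $Y_i$ with $1\le i\le j$, the form \eqref{shape}
has a pole of order at least $2-\alpha m_i>1$ along $u=\infty$. So $W$ restricts to zero
on $Y_1,\dots,Y_j$. Apply Lemma~\ref{few}.
\end{proof}

\begin{proposition}\label{bottom}
There is an absolute constant $n_0$ such that $E_n$ is one of $B_0,\dots,B_r$ whenever
$n_0\le n<d$.
\end{proposition}

\begin{proof}
Choose $\nu\ge3$ with $\binom{\nu-1}2>4\kappa$. Lemma~\ref{crude} and
Proposition~\ref{count}(2) imply $e_{r+1}\le\nu$. Let $2\nu\le n<d$. By
Lemma~\ref{tower} and Proposition~\ref{chain}, it suffices to find a nonzero member of
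$S_n$ with a root in $\DD_{r+1}$.

If there is none, the reduction of $S_n$ on $Y_{r+1}$ consists of functions on
$B_{r+1}$. Then $M_n$ is a sum of at least $n(n+3)/2$ fibers $f$. Also
$M_d\cdot f\ge m_{r+1}$, since $1,F\in S_d$. By \eqref{bezout}, we get
$e_{r+1}\ge(n+3)/2>\nu$, a contradiction.
\end{proof}

\begin{subsct}\label{leading}
{\bf Leading coefficients.} For $1\le i\le r$, Proposition~\ref{chain} gives
$$
\bar F=h_i\,Q_i(u)^{m_{i-1}}\quad\text{on }Y_i,
$$
where $Q_i$ is monic and its roots are the conjugates of $u=0$. The stabilizer of
$\DD_i$ acts by translations, so $h_i\in\CC(B_i)$ and $Q_i(u)\in\CC(Y_i)$. By Taylor's
formula, $h_i$ is the reduction on $C$ of $\partial_y^{m_i}F/m_i!$. Comparing
coefficients of $u^{m_{i-1}}$ gives
\begin{equation}\label{twist}
h_{i-1}=h_i\,Q_i'(0)^{m_{i-1}}\quad\text{in }\CC(B_{i-1})\qquad(2\le i\le r).
\end{equation}
\end{subsct}

\begin{lemma}\label{sigma}
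Let $1\le l\le r$ with $e_l\ge6$. Let $\Sigma\subset B_l$ consist of the special points
and the points on $L$. Then $m_l$ divides the order of $h_l$ at each point outside
$\Sigma$, and
$$
\#\Sigma\le25g_l+12+3e_l.
$$
\end{lemma}

\begin{proof}
Let $I$ be the set of $i$ with $a_i\ge a_{l+1}$. By \eqref{incr}, it contains none of
$1,\dots,l$. Multiply \eqref{slopes} by $P_i$ and sum over $I$. The terms with
$i,i'\in I$ cancel in pairs, and the others are nonnegative. So
$$
(1-3/e_l)\,P_{l+1}\cdot B_l\le\sum_{i\in I}P_i^2\le3(2g_l+1),
$$
by \eqref{bmy} and Proposition~\ref{count}(1). As $g_l\ge1$, it follows from
\eqref{adj} that $B_l$ has at most $12(2g_l+1)$ special points.

Write $m:=m_l$ and $e:=e_l$. The horizontal part of the divisor of $(dx\wedge dy)^m/F$
is $(d-3m)L-\cC$. Its reduction on $Y_l$ is $(dx\wedge du)^m/\bar F$, which has a pole
of order $m$ along $B_l$ with residue $\pm dx^m/h_l$. At a nonspecial point $p$ of
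$B_l$, the threefold is smooth and the special fiber has normal crossings. Hence
$$
\ord_p(dx^m/h_l)=(d-3m)(L\cdot B_l)_p.
$$
This proves the divisibility. It also shows that each nonspecial point on $L$ is a zero
of $dx^m/h_l$ of order at least $d/2$.

On $B_l$, the function $x$ has degree at most $e$. The function $h_l$ has degree at most
$de$, since it is the reduction of a member of $S_d$. So $dx^m/h_l$ has at most
$m(2g_l+2e)+de$ zeros. Thus at most $4g_l/e+4+2e\le g_l+3e$ nonspecial points lie on
$L$.
\end{proof}

\begin{proposition}\label{sharp}
Let $1\le j\le l\le r$ with $e_l\ge6$. Then
$$
\frac{(e_j-3)^2}2\le g_j+\kappa(2g_l+1)+\frac{e_j}{e_l}(25g_l+12+3e_l).
$$
\end{proposition}

\begin{proof}
Take $\alpha:=1/m_j$ and $n:=\lfloor e_j\rfloor-3$. Then $\dim W\ge(e_j-3)^2/2$. Let
$\Sigma$ be as in Lemma~\ref{sigma}. For $j\le i\le l$, let $\Sigma_i$ be its preimage
in $B_i$. By \eqref{twist}, the functions $h_i$ and $h_l$ agree up to an $m_j$-th power
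in $\CC(B_i)$. So $h_i^\alpha$ is locally single-valued on $B_i-\Sigma_i$.

For $j<i\le l$, the integer $m_j$ divides $m_{i-1}$. So the restriction of an element
$w\in W$ to $Y_i$ is $h_i^{-\alpha}$ times a rational $2$-form. For $j\le i\le l$, let
$\rho_i(w)$ be the residue of $w$ along $B_i$. Up to a root of unity, it can be computed
on $Y_i$ or on $Y_{i+1}$, because its $N$-th power is the restriction to $B_i$ of a
section of $N(K_\cY+\cC)$. It is $h_i^{-\alpha}$ times a rational $1$-form. By
\eqref{adj}, it has poles only at special points, and their order is at most $1$. We now
cut $W$ down in two steps.

First, let $W_l\subseteq W$ consist of the elements that restrict to zero on all big
components other than $Y_1,\dots,Y_l$. By Lemma~\ref{few}, its codimension is at most
$\kappa\sum_{i\notin\{1,\dots,l\}}\chi(U_i)$. For $w\in W_l$, the form $\rho_l(w)$ is
regular outside $\Sigma_l$.

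Second, let $j<i\le l$. Suppose we have a graded subspace $W_i$ on which $\rho_i$ is
regular outside $\Sigma_i$. Let $q\in B_i-\Sigma_i$. Near the fiber $Z_q$, the
restriction of $w\in W_i$ to $Y_i$ is a single-valued section of
$\omega_{Y_i}(\Delta_i)$. Its residue is a section of the dualizing sheaf of the nodal
curve $\Delta_i$. Apply the residue theorem to the vertical components, and recall that
$\rho_i(w)$ is regular at $q$. We find that, on each connected component of
$Z_q\cap\Delta_i$, the residues of $\rho_{i-1}(w)$ at the points of $B_{i-1}$ add up to
zero. Making all these residues vanish therefore imposes at most
$p_q-c'_q\le\epsilon_q$ linear conditions, by \eqref{defect}. Imposing them for all $q$,
we get a graded subspace $W_{i-1}\subseteq W_i$ on which $\rho_{i-1}$ is regular outside
$\Sigma_{i-1}$.

By Proposition~\ref{count}(1), the last subspace $W_j$ has codimension at most
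$\kappa(2g_l+1)$ in $W$. We claim that $\rho_j$ is injective on it. Let $w\in W_j$ with
$\rho_j(w)=0$. We may assume that $w$ is homogeneous.

If $j<l$, then on a general fiber of $Y_{j+1}$ the element $w$ gives a rational $1$-form
with at most one pole, which is simple. So $w$ restricts to zero on $Y_{j+1}$, and
$\rho_{j+1}(w)=0$. Continuing, we see that $w$ restricts to zero on
$Y_{j+1},\dots,Y_l$.

Next, suppose that $w$ is nonzero on $Y_i$ with $1\le i\le j$. The pole of \eqref{shape}
along $u=\infty$ has order $2+\deg\bar G-m_i/m_j\ge1$. So this order is exactly $1$, and
the residue along $B_i$ is nonzero. Hence $w$ is nonzero on $Y_{i+1}$. Continuing, we get
$\rho_j(w)\ne0$, which is false. Thus $w$ restricts to zero on every big component, and
$w=0$ by Lemma~\ref{few}.

The image of $\rho_j$ lies in the space of sections of a line bundle on $B_j$ of degree
at most $2g_j-2+\#\Sigma_j$. So $\dim W_j\le g_j+\#\Sigma_j$. As
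$\#\Sigma_j\le(e_j/e_l)\#\Sigma$, Lemma~\ref{sigma} completes the proof.
\end{proof}

\begin{theorem}\label{genus}
There are absolute constants $n_0$ and $c_1$ with the following property. Let $C$ be a
smooth limit of degree $d>n_0$, and let the $E_n$ be as in Subsection~\ref{setup}. Let
$n_0\le n<d$, and put $e:=e(E_n)$ and $e_*:=e(E_{n_0})$. Then
$$
2g(E_n)-2\ge\max\big(e^2/c_1,\;e^2-c_1e\,e_*\big).
$$
\end{theorem}

\begin{proof}
Take $n_0\ge9$ as in Proposition~\ref{bottom}. By \eqref{delta}, we have
$e\ge e_*\ge(n_0+3)/2\ge6$. The case $E_n=C$ is clear. So let $E_n=B_j$ and
$E_{n_0}=B_l$ with $1\le j\le l\le r$.

Lemma~\ref{crude} with $\nu:=\lceil e\rceil-1$ and Proposition~\ref{count}(1) give
$(e-3)^2\le2\kappa(2g_j+1)$. Enlarging $n_0$, we get $2g_j-2\ge e^2/(4\kappa)$.

The curve $B_l$ is birational to a projective curve of degree at most $n_0e_*$, so
$g_l\le n_0^2e_*^2$. The second bound now follows from Proposition~\ref{sharp}.
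\end{proof}

\section{Gonality}\label{gonality}

\begin{lemma}\label{cast}
Let $\pi\colon D'\to D$ be a map of degree $\rho$ between smooth projective curves, and
let $w$ generate $\CC(D')$ over $\CC(D)$. Let $Z$ and $Z'$ be effective divisors on $D$
and $D'$ such that the poles of $w$ are bounded by $\pi^*Z+Z'$. Then the ramification
divisor of $\pi$ has degree at most
$$
\rho(\rho-1)\deg Z+2(\rho-1)\deg Z'.
$$
\end{lemma}

\begin{proof}
For $0\le i\le\rho$, the coefficient of degree $\rho-i$ in the minimal polynomial of $w$
is a section of $\cO_D(iZ+\pi_*Z')$. So the discriminant is a nonzero section of
$\cO_D(\rho(\rho-1)Z+2(\rho-1)\pi_*Z')$. Its divisor contains the branch divisor.
\end{proof}

\begin{theorem}\label{main}
There is an absolute constant $c_0$ with the following property. Let $C$ be a smooth
complex projective curve that is a limit of smooth plane curves of degree $d\ge4$. If
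$C$ has a map of degree $k$ onto a smooth curve $B$ of genus $h$, then
$$
d\le c_0\,k\sqrt{h+1}.
$$
\end{theorem}

\begin{proof}
We may assume $d>n_0$. For a curve $D$ dominated by $C$, put
$$
\gamma(D):=(2g(D)-2)/e(D).
$$
Then $\gamma(C)=d-3$. By the Riemann--Hurwitz formula, passing from $D$ to a cover $D'$
dominated by $C$ increases $\gamma$ by the degree of the ramification divisor divided by
$e(D')$. Call $\deg Z/e(D)$ the \emph{normalized degree} of a divisor $Z$ on $D$. It is
preserved by pullback.

For $n_0\le n<d$, let $D_n$ be the curve whose function field is generated by $\CC(B)$
and $V_n$. Then $D_{d-1}=C$. Let $\rho_{n_0}$ be the degree of $D_{n_0}\to B$, and for
$n>n_0$ let $\rho_n$ be the degree of $D_n\to D_{n-1}$. The product of all the $\rho_n$
is $k$. Lemma~\ref{cast}, with $Z=0$ and $w$ general in $V_{n_0}$, gives
\begin{equation}\label{start}
\gamma(D_{n_0})\le2hk/d+2n_0\rho_{n_0}.
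\end{equation}

Now let $n>n_0$. Put $\nu:=n-1$, $e:=e(E_\nu)$, $g':=g(E_\nu)$ and $\tau:=e_*/e\le1$. Take
$\psi\in V_n$ and $\psi_0\in V_\nu$ general. Then $w:=\psi/\psi_0$ generates $\CC(D_n)$
over $\CC(D_\nu)$. On $C$, its poles are bounded by the effective divisor
$\dv(\psi_0)+nH$, which has normalized degree $n$. This divisor contains the pullback of a
moving divisor on $E_\nu$, of normalized degree $\delta_\nu/e$. Let $Z$ be the pullback of
that moving divisor to $D_\nu$. Lemma~\ref{cast} then gives
\begin{equation}\label{step}
\gamma(D_n)\le\gamma(D_\nu)+(\rho_n-1)(2n-\delta_\nu/e).
\end{equation}

We estimate the last factor. If the moving divisor is special, then
$\delta_\nu\ge\nu^2$ by Clifford's theorem, and so $2\nu-\delta_\nu/e\le e$. Otherwise,
Riemann--Roch and \eqref{delta} give
$$
\nu^2/2+g'\le\delta_\nu\le\nu e.
$$
Write $2g'=(1-\varepsilon)e^2$ and $\nu=(1+\sigma)e$. Then $\sigma^2\le\varepsilon\le1$,
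and
$$
2\nu-\delta_\nu/e\le e\big(1+\sigma+(\varepsilon-\sigma^2)/2\big)
\le e\big(1+2\sqrt\varepsilon\big).
$$
By Theorem~\ref{genus}, $\varepsilon\le c_1\tau$. So in both cases
$$
2n-\delta_\nu/e\le e\big(1+2\sqrt{c_1\tau}+2\tau\big).
$$
The same theorem gives
$$
\gamma(D_\nu)\ge\gamma(E_\nu)\ge e\max(1/c_1,\,1-c_1\tau)>0.
$$
Hence $2n-\delta_\nu/e\le(1+c_2\sqrt\tau)\gamma(D_\nu)$ for an absolute constant
$c_2\ge0$, and \eqref{step} yields
$$
\gamma(D_n)\le\rho_n\big(1+c_2\sqrt\tau\big)\gamma(D_\nu).
$$

If $E_n=E_\nu$, then $D_n=D_\nu$ and this step may be skipped. At each remaining step $e$
at least doubles, so the successive values of $\tau$ are at most $1,1/2,1/4,\dots$. Put
$c_3:=\prod_{i\ge0}(1+c_22^{-i/2})$, a finite absolute constant. Multiplying the
inequalities and using \eqref{start}, we get
$$
d-3\le c_3\,\frac k{\rho_{n_0}}\,\gamma(D_{n_0})
\le2c_3\Big(\frac{hk^2}d+n_0k\Big).
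$$
The theorem follows.
\end{proof}

\begin{corollary}\label{cor}
There is an absolute constant $c>0$ such that every smooth limit of smooth plane curves of
degree $d\ge4$ has gonality at least $cd$ and Clifford index at least $cd-3$. In
particular, for each $k$, curves of gonality $k$ are limits of smooth plane curves in only
finitely many degrees.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{main} with $h=0$. The Clifford index is at least the gonality minus
$3$, by \cite{CM}.
\end{proof}

\begin{remark}
Only the constants can be improved. A smooth limit has gonality at most $d-1$, by
semicontinuity. Moreover, for all $k$ and $e$ with $ke\ge4$, the family $E^k+tG=0$ with
$\deg E=e$ gives a smooth limit of degree $d=ke$ with a map of degree $k$ onto a curve of
genus $h=\binom{e-1}2$. For this limit, $d\ge k\sqrt{h+1}$.
\end{remark}

\begin{thebibliography}{HMX}

\bibitem[A]{A} V.~Alexeev, \emph{Boundedness and $K^2$ for log surfaces},
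Internat. J. Math. \textbf{5} (1994), 779--810.

\bibitem[CU]{CU} M.~Canedo and G.~Urz\'ua, \emph{Degenerations of the complex
projective plane with only rational singularities}, arXiv:2607.19348.

\bibitem[CM]{CM} M.~Coppens and G.~Martens, \emph{Secant spaces and Clifford's
theorem}, Compositio Math. \textbf{78} (1991), 193--212.

\bibitem[DS]{DS} K.~DeVleming and D.~Stapleton, \emph{Smooth limits of plane curves
of prime degree and Markov numbers}, J. \'Ec. polytech. Math. \textbf{11} (2024),
683--731.

\bibitem[EMS]{EMS} E.~Esteves, N.~Medeiros and W.~Sousa, \emph{Limits of dual curves
via foliations}, arXiv:1909.08647.

\bibitem[vG]{vG} L.~van Gastel, \emph{Characteristic numbers of plane curves: an
excess intersection theoretical approach}, in Enumerative algebraic geometry
(Copenhagen, 1989), Contemp. Math. \textbf{123}, 1991.

\bibitem[GS]{GS} G.-M.~Greuel and J.~Steenbrink, \emph{On the topology of smoothable
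singularities}, Proc. Sympos. Pure Math. \textbf{40}, Part 1 (1983), 535--545.

\bibitem[G]{G} E.~Griffin, \emph{Families of quintic surfaces and curves},
Compositio Math. \textbf{55} (1985), 33--62.

\bibitem[H]{H} P.~Hacking, \emph{Compact moduli of plane curves}, Duke Math. J.
\textbf{124} (2004), 213--257.

\bibitem[HMX]{HMX} C.~Hacon, J.~McKernan and C.~Xu, \emph{ACC for log canonical
thresholds}, Ann. of Math. \textbf{180} (2014), 523--571.

\bibitem[Ha]{Ha} B.~Hassett, \emph{Stable log surfaces and limits of quartic plane
curves}, Manuscripta Math. \textbf{100} (1999), 469--487.

\bibitem[Ka]{Ka} S.~Katz, \emph{Discriminants and limits of duals of plane curves},
in Enumerative algebraic geometry (Copenhagen, 1989), Contemp. Math. \textbf{123},
1991.

\bibitem[KMM]{KMM} S.~Keel, K.~Matsuki and J.~McKernan, \emph{Log abundance theorem
for threefolds}, Duke Math. J. \textbf{75} (1994), 99--119.

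\bibitem[KM]{KM} J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic
varieties}, Cambridge Tracts in Math. \textbf{134}, 1998.

\bibitem[L]{L} A.~Langer, \emph{Logarithmic orbifold Euler numbers of surfaces with
applications}, Proc. London Math. Soc. \textbf{86} (2003), 358--396.

\bibitem[MS]{MS} T.~Matsuoka and F.~Sakai, \emph{The degree of rational cuspidal
curves}, Math. Ann. \textbf{285} (1989), 233--247.

\bibitem[M]{M} S.~Mori, \emph{On a generalization of complete intersections},
J. Math. Kyoto Univ. \textbf{15} (1975), 619--646.

\bibitem[MN]{MN} M.~Musta\c t\u a and J.~Nicaise, \emph{Weight functions on
non-Archimedean analytic spaces and the Kontsevich--Soibelman skeleton},
Algebr. Geom. \textbf{2} (2015), 365--404.

\bibitem[S]{S} M.~Suzuki, \emph{Sur les op\'erations holomorphes du groupe additif
complexe sur l'espace de deux variables complexes}, Ann. Sci. \'Ecole Norm. Sup.
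\textbf{10} (1977), 517--546.

\bibitem[Z]{Z} H.~G.~Zeuthen, \emph{Almindelige Egenskaber ved Systemer af plane
Kurver}, Kongelige Danske Videnskabernes Selskabs Skrifter, 1873.

\end{thebibliography}

\end{document}
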